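\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\La{\Lambda}
\def\la{\lessapprox}
\def\ga{\gtrapprox}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\F{\mathcal{F}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\T{\mathcal{T}}
\def\dv{\operatorname{div}}
\def\curl{\operatorname{curl}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[The magnetized Euler--Poisson system in 3D]{Global solutions with vorticity of the magnetized Euler--Poisson system in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Euler--Poisson system describes a compressible electron fluid moving in its own electric field. For this system, as for the other undamped fluid models of a plasma, global stability of a constant state in three dimensions has been known only for irrotational perturbations. We prove that an arbitrarily weak uniform magnetic field removes this restriction: every sufficiently small, smooth, localized and neutral perturbation gives a global smooth solution, which decays and scatters. No symmetry is assumed and the vorticity is arbitrary. To our knowledge this is the first global stability theorem for a constant state of a three-dimensional compressible fluid without dissipation that allows general vortical data.
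\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main result}

Most plasmas, in space and in the laboratory, lie in a magnetic field. Consider electrons moving through a fixed ion background and a uniform field parallel to $e_3$. In the electrostatic approximation, with time measured by the plasma frequency and length by the Debye length, the density $1+n$ and the velocity $v$ satisfy
\begin{equation}\label{EP}
\begin{split}
&\partial_tn+\dv((1+n)v)=0,\\
&\partial_tv+v\cdot\nabla v+\nabla\mathfrak h(n)+b\,e_3\times v=\nabla\phi,\\
&\Delta\phi=n,
\end{split}
\end{equation}
on $\R^3$. The enthalpy $\mathfrak h$ is any smooth function with $\mathfrak h'(0)=1$, and $b>0$ is the ratio of the cyclotron frequency to the plasma frequency. The last term on the left can also be read as a Coriolis force.

The system is quasilinear and conserves energy. A smooth solution could break down through the steepening of sound waves or through the stretching of vorticity. We show that neither happens near the equilibrium $n=0$, $v=0$.

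\begin{theorem}\label{Main}
There is $b_0>0$ such that, for every $b\in(0,b_0]$, there are $N=N(b)$ and $\bar\eps=\bar\eps(b,\mathfrak h)>0$ with the following property. Assume that
\begin{equation}\label{data}
\sum_{|\alpha|\le N}\|\jb{x}^{N+3}\partial^\alpha(n^0,v^0)\|_{L^2}=\eps_0\le\bar\eps,\qquad\int_{\R^3}n^0\,dx=0 .
\end{equation}
Then \eqref{EP} has a unique global solution $(n,v,\nabla\phi)\in C([0,\infty):H^N)$ with initial data $(n^0,v^0)$. For $t\geq0$ and $T\ge1$,
\begin{equation}\label{concl}
\|(n,v,\nabla\phi)(t)\|_{H^N}\lesssim\eps_0\jb{t}^{C\eps_0},\qquad
\Big(\frac1T\int_T^{2T}\|(n,v,\nabla\phi)(t)\|_{W^{4,\infty}}^2dt\Big)^{1/2}\lesssim\frac{\eps_0}{T}.
\end{equation}
Moreover, the solution differs from a solution of the linearized system by $O(\eps_0\jb{t}^{-1/2})$ in $L^2$.
\end{theorem}

\begin{remark}
We comment on the scope of the theorem.
\begin{itemize}
\item Apart from neutrality, the hypothesis is an open condition. In particular $\curl v^0$ may be as large as the other derivatives of the data.
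\item The threshold $b_0$ is absolute. The other constants are not uniform as $b\to0$.
\item The smallness of $b$ is used to analyze the dispersion relations. We do not treat strong fields, mobile ions, or the full Maxwell equations.
\end{itemize}
\end{remark}

\subsection{Related models}

\subsubsection{Plasmas without a background field}
For a neutral gas, small smooth data can produce singularities \cite{Sid}. Guo \cite{Guo} found that the electric field prevents this: for $b=0$, small neutral irrotational solutions of \eqref{EP} are global. The same conclusion was obtained for ions \cite{GuPa}, for the one-fluid Euler--Maxwell system \cite{GeMa,IoPa}, and for the full two-fluid Euler--Maxwell system by Guo, Ionescu and Pausader \cite{GIP}, which is our starting point. See \cite{DIP} for two dimensions.

All these results require the generalized vorticity to vanish, because this quantity is transported and does not disperse. Ionescu and Lie \cite{IoLi} emphasize this obstruction. For the one-fluid Euler--Maxwell system with vorticity of size $\delta$, they prove existence up to time $c/\delta$. For magnetized ion flows, local existence and the Zakharov--Kuznetsov limit are established in \cite{LLS}.

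\subsubsection{Rotating fluids}
The term $e_3\times v$ makes vorticity disperse, though only at the rate $t^{-1}$. For the incompressible Euler--Coriolis system, Guo, Pausader and Widmayer \cite{GPW} proved global regularity for small axisymmetric data, and Ren and Tian \cite{ReTi} removed the symmetry. For compressible rotating fluids, rotation is known to increase the lifespan \cite{KPTW}. System \eqref{EP} contains the Euler--Coriolis dynamics at high frequencies, coupled resonantly to plasma oscillations.

\subsection{Description of the method}

The linearized system has two kinds of waves. With $\theta$ the angle between $\xi$ and $e_3$, their frequencies are
\[
\La_P\approx\sqrt{1+|\xi|^2+b^2\sin^2\theta}\quad\text{(Langmuir waves)},\qquad\La_I\approx b\cos\theta\quad\text{(inertial waves)}.
\]
The proofs in \cite{GPW,ReTi} propagate more than one derivative of the profile in $\xi$. This is not available here, since the coupling creates surfaces of space-time resonances, in the sense of \cite{GMS}. In addition, $\La_P$ is discontinuous at the origin, and its Hessian degenerates on a surface which reaches the origin.

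\subsubsection{Choice of the norms}
We split the profile into the increments produced at dyadic times $T$ and prove two bounds on each. The first is an $L^2$ bound $T^{-1/2-\beta}$, which corresponds to just over half a derivative in $\xi$. The second is a direct estimate of the future decay of the increment. As in \cite{GIP,IoPa}, the increments are cut into atoms localized in space and frequency. As in \cite{DIP,IoLi}, we use high regularity in the rotation field, which here reduces trilinear integrals to the meridian plane.

\subsubsection{Analysis of the bilinear operators}
For interactions of two Langmuir waves and one inertial wave, a bilinear estimate gives $T^{-1/2}$ using the curvature of only one input. Any further power gain is then enough. We obtain one from the fact that the planar resonant set projects to a curve, without determining this set or assuming that it is nondegenerate.

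Interactions of three inertial waves are critical. We show that the cancellation discovered by Ren and Tian \cite{ReTi} has an exact compressible analogue. It allows us to write the symbol as a combination of the phase and its gradient, in the spirit of \cite{PuSh}, and to close a weighted energy estimate without loss.

\subsubsection{Organization of the paper}
Sections \ref{secE} and \ref{secD} contain the energy estimates and the diagonalization. Section \ref{secM} reduces Theorem \ref{Main} to a bootstrap proposition, which is proved in Sections \ref{secL}--\ref{secF}. The appendices, which are independent of the bootstrap, describe the dispersion relations and the resonances.

\section{Energy estimates and local existence}\label{secE}

Let $\Omega=x_1\partial_2-x_2\partial_1$ and $W=(n,v,\nabla\phi)$. For $1\le l\le N$ set
\[
\mathcal E_0=\sum_{|\alpha|+j\le N}\|\partial^\alpha\Omega^jW\|_{L^2},\qquad
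\mathcal E_l=\sum_{|\alpha'|\le l,\ |\alpha'|\le|\alpha|\le N}\|x^{\alpha'}\partial^\alpha W\|_{L^2},
\]
and let $\A_0=\|(n,v)\|_{W^{1,\infty}}+\|\Omega(n,v)\|_{L^\infty}$.

\begin{proposition}\label{Energy}
Data as in \eqref{data} give a unique local solution. It continues as long as $\|n\|_{L^\infty}$ is small and $\int\A_0\,dt$ is finite, and
\[
\mathcal E_l(t)\lesssim\eps_0\jb{t}^l\exp\Big(C\int_0^t\A_0\Big),\qquad0\le l\le N.
\]
\end{proposition}

\begin{proof}
We have $\partial_t\nabla\phi=-\mathcal R((1+n)v)$, where $\mathcal R=\nabla\Delta^{-1}\dv$. So \eqref{EP} is a symmetrizable hyperbolic system with a bounded nonlocal term, and the local theory of \cite{Ka} applies. For a differential operator $Z$, differentiate
\[
\int_{\R^3}\mathfrak h'(n)|Zn|^2+(1+n)|Zv|^2+|Z\nabla\phi|^2\,dx .
\]
The magnetic term drops out, and the top order and electric terms cancel up to commutators.

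If $Z$ is a product of derivatives and Lie derivatives along $\Omega$, it commutes with the linearized system. The nonlinear commutators are $O(\A_0\mathcal E_0)$ in $L^2$ by the Gagliardo--Nirenberg inequalities, whose proof by integration by parts applies to any family of divergence-free vector fields.

If $Z=x^{\alpha'}\partial^\alpha$, we apply these inequalities after rescaling each annulus $|x|\sim r_0\geq1$. The nonlinear commutators are bounded there by $\A_0\sum_{j\le|\alpha|}r_0^{|\alpha'|+j-|\alpha|}\|\nabla^jW\|_{L^2(|x|\sim r_0)}$, so they are $O(\A_0\mathcal E_l)$. The commutator of $x^{\alpha'}$ with the first order terms is $O(\mathcal E_{l-1})$. So is that of $Z$ with $\mathcal R$, because $\mathcal R$ is homogeneous of degree zero and $|\alpha'|\le|\alpha|$. Gronwall's inequality and induction on $l$ finish the proof.
\end{proof}

\section{Derivation of the dispersive system}\label{secD}

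We write $x=(x_h,z)$, $r=|x_h|$, $\xi=(\xi_h,\zeta)$, $\rho=|\xi_h|$, $k=|\xi|$ and $\cos\theta=\zeta/k$. The operator $P_\mu$ is a smooth projection to $k\sim\mu\in2^{\mathbb Z}$. Set
\[
U=(a,m),\qquad a=\jb{\nabla}|\nabla|^{-1}n,\qquad m=(1+n)v .
\]
Since $n\nabla\phi=\dv(\nabla\phi\otimes\nabla\phi-\frac12|\nabla\phi|^2\mathrm{Id})$, system \eqref{EP} becomes
\begin{equation}\label{Ueq}
\partial_tU+iL(D)U=\N=(0,\dv\mathcal S),\qquad
L(\xi)(a,m)=\Big(\frac{\jb{k}}k\xi\cdot m,\ \frac{\jb{k}}ka\,\xi-ib\,e_3\times m\Big).
\end{equation}
Here $\mathcal S$ is a quadratic form in $(n,m,\nabla\phi)$ plus a remainder $O(|(n,m)|^3)$. The Hermitian matrix $L$ has characteristic polynomial
\begin{equation}\label{char}
\omega^4-(\jb{k}^2+b^2)\omega^2+b^2\jb{k}^2\cos^2\theta .
\end{equation}
Its roots are $\La_{P\pm}=\pm\La_P$ and $\La_{I\pm}=\pm\La_I$, where
\begin{equation}\label{roots}
\La_P=\jb{k}\varpi^{1/2},\qquad\La_I=b\cos\theta\,\varpi^{-1/2},\qquad\varpi=1+\frac{b^2\sin^2\theta}{\jb{k}^2}\big(1+O(b^2)\big),
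\end{equation}
and $\varpi$ is analytic in $(b^2\jb{k}^{-2},\sin^2\theta)$.

The eigenprojections $\Pi_\sigma$ are symbols of order zero, that is, $|\nabla^l\Pi_\sigma|\lesssim_lk^{-l}$. Indeed, $L/\jb{k}$ is analytic in $(\xi/k,b/\jb{k})$, with eigenvalues $\pm1,0,0$ when $b=0$. So $\Pi_{P\pm}$ and $\Pi_I=\Pi_{I+}+\Pi_{I-}$ are analytic in these variables. The matrix $L\Pi_I/\jb{k}$ vanishes when $b/\jb{k}=0$ and when $\cos\theta=0$, hence $\Pi_{I\pm}=\frac12(\Pi_I\pm L\Pi_I/\La_I)$ are analytic too. On the range of $\Pi_I$ we have $a=O(\jb{k}^{-1})|U|$, and so $n=O(k\jb{k}^{-2})|U|$.

For an interaction with inputs $(\sigma_1,\xi_1)$, $(\sigma_2,\xi_2)$ and output $(\sigma_3,\xi_3)$, $\xi_3=\xi_1+\xi_2$, we write
\[
\La_j=\La_{\sigma_j}(\xi_j),\qquad\Pi_j=\Pi_{\sigma_j}(\xi_j),\qquad V_j=\nabla\La_{\sigma_j}(\xi_j),\qquad\Phi=\La_3-\La_1-\La_2 .
\]
Let $B[U_1,U_2]$, with $U_j=(a_j,m_j)$ in the range of $\Pi_j$, be the symmetrized symbol of the quadratic part of $\Pi_3\N$. On the region $k_j\sim\mu_j$, let $\M$ be the class of symbols with uniformly bounded derivatives in the variables $\xi_j/\mu_j$, taken for the smallest frequency and one of the other two. By Fourier series, such a symbol is a rapidly convergent sum of products of multipliers in $\xi_1$, $\xi_2$ and $\xi_3$. Formula \eqref{Ueq} shows that $B\in\mu_3\M$.

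\begin{lemma}\label{Null}
Let $J=n_1m_2+n_2m_1$ and $G=\big(k_3\jb{k_3}^{-1}(m_1\cdot m_2+\mathfrak h''(0)n_1n_2),J\big)$. Then
\begin{equation}\label{null}
B=\Pi_3\Big[i\Phi\,(0,J)-i\La_3G+b\Big(\frac{\zeta_1}{\La_1}-\frac{\zeta_2}{\La_2}\Big)(0,m_1\times m_2)\Big].
\end{equation}
If the three waves are inertial and $\mu_2\ll\mu_1$, then
\begin{equation}\label{para}
B+i(m_2\cdot\xi_1)\mathbf 1_{\sigma_3=\sigma_1}U_1\ \in\ \mu_2\M+\min(\mu_1,1)\,\Phi\,\M .
\end{equation}
\end{lemma}

\begin{proof}
In the variables $(a,v)$ the quadratic symbol is
\[
B'=-i\Big(\frac{\jb{k_3}}{k_3}\xi_3\cdot J,\ (m_1\cdot\xi_2)m_2+(m_2\cdot\xi_1)m_1+\mathfrak h''(0)n_1n_2\xi_3\Big).
\]
Since $m=v+nv$, we have $B=\Pi_3[B'+i\Phi(0,J)]$. The velocity equation can be written as
\[
\partial_tv+\nabla(\mathfrak h-\phi+|v|^2/2)+b\,e_3\times(1+n)v=v\times q,\qquad q=\curl v-bn\,e_3 .
\]
Thus $B'=-iL(\xi_3)G+(0,m_1\times q_2+m_2\times q_1)$. Linear waves satisfy $\partial_tq=b\,\partial_3m$, so $q_j=-b(\zeta_j/\La_j)m_j$. This gives \eqref{null}. For \eqref{para}, insert $n_j=O(k_j\jb{k_j}^{-2})$, $\xi_1\cdot m_1=\La_1n_1$ and $\Pi_3\Pi_1=\mathbf 1_{\sigma_3=\sigma_1}\Pi_1+O(\mu_2/\mu_1)$ in the first formula for $B'$.
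\end{proof}

\section{Main definitions and the bootstrap proposition}\label{secM}

We fix $b$ and choose, in this order, parameters
\[
1\gg\delta_0\gg\delta_1\gg\delta_2\gg\delta_3\gg\beta,\qquad s=\tfrac12+\beta,\qquad\gamma=\beta\delta_3/100,\qquad\gamma\gg\kappa\gg1/N .
\]
Constants $C$ in exponents depend only on $b$. For dyadic $T\ge1$, let $\chi_T$ be a smooth partition of unity subordinate to $I_T=[T/2,2T]$, with $I_1=[0,2]$. For a solution on $[0,T_*]$ we decompose the profile as
\[
f(t)=e^{itL}U(t)=\sum_Tg_T(t),\qquad g_T(t)=\mathbf 1_{T=1}U(0)+\int_0^t\chi_T(t')e^{it'L}\N(t')\,dt' .
\]
Superscripts $P$ and $I$ denote the Langmuir and inertial parts.

\begin{definition}
The norm $\|g\|_{X_T}$ is the infimum of $\int\|g_\tau\|_{L^2}d\tau+\|\mathfrak r\|_{L^2_tL^2_x\cap L^\infty_tL^2_x}$ over the representations
\begin{equation}\label{XT}
g(t)=\int_{|\tau|\le T^{-\delta_0}}e^{it\tau}g_\tau\,d\tau+\mathfrak r(t),\qquad t\in[0,16T]\cap[0,T_*],
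\end{equation}
where point masses in $\tau$ are allowed. We set
\begin{align*}
[g]_T&=\sup_\mu\big(\|P_\mu g^I\|_{X_T}+(1+\mu^{-4/5})\|P_\mu g^P\|_{X_T}\big),\\
\mathcal D_T&=\sup_{T_1\ge8T}\ \sup_\mu\ T_1^{1/2}\mu^{-1/4}\jb{\mu}^7\sum_{j\le1}\|\Omega^je^{-itL}P_\mu g_T^I(2T)\|_{L^2(I_{T_1})L^\infty},\\
\A(t)&=\sum_\mu\sum_{j\le1}\jb{\mu}^5\|\Omega^jP_\mu U(t)\|_{L^\infty}.
\end{align*}
\end{definition}

\begin{proposition}\label{Boot}
Let $\eps_0\le\eps_1\ll1$. Assume that $\|n\|_{L^\infty}$ is small on $[0,T_*]$ and that, for all $T$,
\begin{align}
[g_T]_T&\le\eps_1T^{-s},\label{B1}\\
\mathcal D_T&\le\eps_1T^{-\beta/8}\qquad\text{if }4T\le T_*,\label{B2}\\
\|\A\|_{L^2(I_T\cap[0,T_*])}&\le\eps_1T^{-1/2}.\label{B3}
\end{align}
Then these bounds hold with $C(\eps_0+\eps_1^2)$ in place of $\eps_1$, the second one whenever $2T\le T_*$.
\end{proposition}

Let $\Gamma=|\xi|\nabla_\xi$, acting on Fourier transforms. By \eqref{B3}, $\int_0^t\A_0\lesssim\eps_1\log(2+t)$. Proposition \ref{Energy}, the divergence form of $\N$ and neutrality then give, for $l\le N/4$,
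\begin{equation}\label{der}
\|\Gamma^lg_T\|_{H^{N/4}}\lesssim\eps_0T^{l+2},\qquad\|\Omega^lg_T\|_{L^2}\lesssim\eps_0T^2,\qquad\|P_\mu g_T\|_{L^2}\lesssim\eps_0\mu T .
\end{equation}
The same bounds hold for the part of $g_T$ produced by each type of interaction.

\subsection{Proof of Theorem \ref{Main}}
Let $\eps_1$ be a large multiple of $\eps_0$. The hypotheses of Proposition \ref{Boot} hold for small $T_*$. Interpolation between \eqref{B1} and \eqref{der} bounds $U$ in $H^{10}$, so $n$ stays small. The improved bounds on $[0,T_*]$ imply the hypotheses on a slightly longer interval: one keeps the representations \eqref{XT} and extends $\mathfrak r$. Hence the solution is global, and \eqref{concl} follows from Proposition \ref{Energy} and \eqref{B3}. By \eqref{B1}, $f(t)$ converges in $L^2$ at the rate $t^{-s}$. Finally $m-v=nv$ is $O(\eps_0^2t^{-1/2})$ in $L^2$ by \eqref{prod} below. \qed

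\section{Proof of Proposition \ref{Boot}, I: atoms and linear estimates}\label{secL}

\subsection{Conventions}
We fix $T$, which we may assume large, and take time norms over $I_T$. We omit powers of $\eps_1$, which are determined by homogeneity. We write $X\la Y$ for $X\lesssim T^{C\kappa}Y$; this absorbs dyadic summations. An error is \emph{negligible} if it is $O(T^{-D})$, where $D$ can be taken as large as needed by increasing $N$.

By \eqref{der} we may discard the frequencies with $k\ge T^\kappa$, $k\le T^{-10}$ or $\rho\le T^{-30}$, and the angular Fourier modes of order above $T^\kappa$. A \emph{wave} is a scalar function $u=e^{-it\La_\sigma(D)}\psi$ obeying these restrictions up to factors $T^{C\kappa}$, and $\|u\|=\|\psi\|_{L^2}$. The multipliers of order zero in $\N$ and $\Pi_\sigma$ commute with rotations about $e_3$, up to constant matrices, and we leave them out of the notation.

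We extend $\La_\sigma(\rho,\zeta)$ evenly in $\rho$. A \emph{planar wave} is a function $w=e^{-it\La_\sigma(D)}\varphi$ on $\R^2$.

\begin{lemma}\label{Waves}
Let $u$ be a wave with $k\sim\mu$.

(i) If $\rho\sim\rho_0$ on the support of $\widehat\psi$, then up to a negligible error $u$ is a sum of $\la1$ terms
\begin{equation}\label{planar}
c(x_h)\,w(t,r,z),\qquad|(r\partial_r)^lc|\lesssim T^{C\kappa(l+1)}\min(\rho_0,1/r)^{1/2}.
\end{equation}
Here $w$ is a planar wave, and $\widehat\varphi(\pm\rho,\zeta)$ is an angular Fourier coefficient of $\widehat\psi$ times $\rho^{1/2}e^{ij\rho/\rho_0}$, with $|j|\la1$.

(ii) For every coordinate $x_j$, and also for planar waves,
\begin{equation}\label{Kato}
\sup_y\|u\|_{L^2(I_T\times\{x_j=y\})}\lesssim\big\|(|\partial_j\La_\sigma|+1/T)^{-1/2}\widehat\psi\big\|_{L^2}.
\end{equation}

(iii) We have $\|u\|_{L^2L^\infty}\la\|u\|$. If $u$ is inertial, then $\|u\|_{L^2L^\infty}\la\mu^{3/2}\|u\|$.
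\end{lemma}

\begin{proof}
(i) Angular integration produces Bessel functions $J_l(\rho r)$ with $|l|\la1$. Write $J_l(y)=\sum_\pm e^{\pm iy}c_\pm(y)$, using the Hankel expansion for $y\ge T^{C\kappa}$, and expand $c_\pm(\rho r)$ in a Fourier series in $\rho/\rho_0$.

(ii) Along each line in the direction $e_j$, the algebraic function $\La_\sigma$ has boundedly many intervals of monotonicity. Change variables and use Plancherel's theorem in $t$. Where $|\partial_j\La_\sigma|\le1/T$, use Bernstein's inequality instead; this costs at most a factor $T^{C\kappa}$, which we allow in \eqref{Kato}.

(iii) Localize dyadically to $\rho\sim\rho_0$, $|\zeta|\lesssim\ell$ and $|\partial_\rho\La_\sigma|+1/T\gtrsim\nu$. Bernstein's inequality in $z$, Sobolev's inequality on $r\sim r_0$ and \eqref{Kato} give
\[
\|u\|_{L^2L^\infty(r\sim r_0)}^2\la\min(\rho_0,1/r_0)\,\ell\,(1+\rho_0r_0)\,\nu^{-1}\|u\|^2\lesssim\rho_0\ell\nu^{-1}\|u\|^2 .
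\]
Here and below $r_0\geq1$ is dyadic, and $r\sim1$ means $r\lesssim1$. By \eqref{grad}, the last factor $\rho_0\ell/\nu$ is $\la1$, and it is $\lesssim\mu^3$ for inertial waves. The region $r\ge T^{100}$ is covered by the bound on $c$.
\end{proof}

\subsection{Atoms}
An increment $g_{T'}$ is \emph{old} if $T'\le T/8$, in which case it is constant on $I_T$. Otherwise it is \emph{recent}. The functions $e^{-itL}\Pi_\sigma P_\mu g_{T'}$ are the \emph{pieces} of $U$. By \eqref{XT}, a recent piece is a remainder of size $T^{-s}$ plus a superposition of modulated waves $e^{it\tau}u_\tau$, with $|\tau|\lesssim T^{-\delta_0}$ and total norm $\lesssim T^{-s}$. Waves are defined for all times, so the endpoint $T_*$ plays no role for them.

We cut the old pieces further by smooth cutoffs to \emph{boxes}, which are rectangles in $(\rho,\zeta)$. First fix the dyadic size of $\rho$ and, for Langmuir waves with $\mu\le1$, that of $|\zeta|+k^2$. Then divide each side into $T^{C_1\kappa}$ parts, with $C_1$ large. By Appendix \ref{AppA}, on a box the planar gradients $\nabla\La_P$ and $\nabla\La_I$ vary by at most $T^{-C_1\kappa/2}$ times $1+|\nabla\La_P|$ and $1/\mu$, respectively. The relative variation of $\partial_\rho\La_P$ is equally small.

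The resulting waves are the \emph{atoms}. Each has a radius $R$ and an amplitude $A$, with
\begin{equation}\label{atom}
\|\nabla^l\widehat\psi\|_{L^2}\lesssim T^{C\kappa(l+1)}R^lA,\qquad
A=\begin{cases}\mu^{1/4}R^{-s}&\text{(Langmuir)},\\(\mu R)^{-s}&\text{(inertial)}.\end{cases}
\end{equation}
To see this, interpolate \eqref{B1} with \eqref{der}. Before the cutoff to a box we get the radius $R_0=T'/\mu$ and the amplitudes $\mu^{4/5}T'^{-s}$ and $T'^{-s}$. If the shortest side $\ell$ of the box is less than $1/R_0$, we take $R=1/\ell$. The amplitude then gains a factor $R_0\ell$ near the axis and $(R_0\ell)^{1/2}$ near the equator, by Sobolev's inequality. The second case arises only for Langmuir waves, with $\ell\ga\mu^2$, and \eqref{atom} follows. Note that $R\ga1/\rho$.

The planar waves of an atom satisfy \eqref{atom} as well. Integration by parts in frequency shows that they live near $t\nabla\La_\sigma(\text{box})$, up to distances $\la R$ and a slight enlargement of the box. A Langmuir box is \emph{folded} if it meets the set $\F$ of Lemma \ref{LemP}, and \emph{regular} otherwise.

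\begin{lemma}\label{Pieces}
(i) Every atom satisfies $K(u):=\|(|\partial_\rho\La_\sigma|+1/T)^{-1/2}\widehat\psi\|_{L^2}\la\mu^{1/4}$. Every atom or piece satisfies
\begin{equation}\label{LS}
\sup_{y\in\R^2}\|\jb{x_h-y}^{-1/2}u\|_{L^2L^2}\la1 .
\end{equation}

(ii) Every atom or piece is $\la T^{-1/2}$ in $L^2L^\infty\cap L^\infty L^\infty$. Langmuir pieces and recent pieces are $\la T^{-1/2-\beta\delta_3}$ in $L^2L^\infty$.

(iii) Any two atoms or pieces satisfy
\begin{equation}\label{prod}
\|uu'\|_{L^2L^2\cap L^\infty L^2}\la T^{-1/2-3\delta_0}.
\end{equation}
\end{lemma}

\begin{proof}
(i) Use \eqref{grad}, \eqref{atom} and $R\ga1/\rho$. For inertial atoms near the equator use also $\|\widehat\psi\|_{L^2(|\zeta|\le\ell)}\la(\ell R)^{1/2}A\la(\ell/\mu)^{1/2}$. Then \eqref{LS} follows from \eqref{Kato}. For recent pieces it is trivial.

(ii) For old inertial pieces use \eqref{B2}; the box cutoffs have integrable kernels. For recent pieces use Lemma \ref{Waves}(iii). The bounds in $L^\infty L^\infty$ follow from Bernstein's inequality in time. It remains to consider a Langmuir atom, and we first prove the bound $T^{-1/2}R^{-\beta}$.

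On a regular box the planar kernel is $\la1/\jb{t}$ by Lemma \ref{LemP}, so $\|w\|_{L^2L^\infty}\la A$ by the $TT^*$ argument. If $R\le\rho T^{1-C\kappa}$, the atom lives in $r\ga\rho T$, and \eqref{planar} gives $(\rho T)^{-1/2}A$. Otherwise it gives $\rho^{1/2}A\la(R/T)^{1/2}A$. Both are $\la T^{-1/2}R^{-\beta}$.

On a folded box, if $R\ga T$ we use Lemma \ref{Waves}(iii). Otherwise the atom lives in $r\sim T$. One of $\partial_\rho^2\La_P$, $\partial_\zeta^2\La_P$ is $\gtrsim1$, and the one-dimensional dispersive estimate in that variable gives
\begin{equation}\label{oneD}
|w|\la(R/T)^{1/2}A\,|E|^{1/2},
\end{equation}
where $E$ is the range of the other frequency variable. This proves the claim, which suffices if $R\ge T^{\delta_3}$.

If $R\le T^{\delta_3}$, the atom lives in $r\ga T^{1-\delta_3}$. On a regular box $|w|\la R/T$. On a folded box only the frequencies with $|\nabla\La_P-(r,z)/t|\le T^{-1/4}$ contribute. By Lemma \ref{LemP}(iv) we may then take $|E|\le T^{-c}$ in \eqref{oneD}, with $c=c(b)>0$.

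(iii) Let $c_1\ll c_2\ll1$ depend only on $b$. If $T'\ge T^{c_1}$ or $\mu\le T^{-2c_1}$, the piece is $\la T^{-c_1/2}$ in $L^2$, by \eqref{B1} and \eqref{der}. Otherwise $|\widehat\psi|\le T^{Cc_1}$, so the part of $\widehat\psi$ within $T^{-c_2}$ of $\{\det\nabla^2\La_\sigma=0\}$ obeys the same bound. The rest is $O(T^{-3/2+Cc_2})$ in $L^\infty$ by stationary phase. Box cutoffs preserve this splitting. Combine it with (ii) and take $\delta_0\le c_1/6$.
\end{proof}

Part (ii) is linear in the constants of \eqref{B1} and \eqref{der}. Summing \eqref{B2} over the old inertial pieces, we see that the improved bound \eqref{B3} follows from the improved bounds \eqref{B1} and \eqref{B2}. So it remains to prove these two. We also note that $\|\N\|_{L^2L^2}\la T^{-1/2-3\delta_0}$.

\subsection{Two general estimates}

\begin{lemma}\label{Time}
Let $G$ be supported in $t\in I_T$, with time Fourier transform $\widetilde G$, and let $T^{-9/10}\le M\le T^{-\delta_0}/2$. Then
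\[
\Big\|\int_0^tG\Big\|_{X_T}\la\sup_{|\tau|\le2M}\|\widetilde G(\tau)\|_{L^2}+M^{-1}\|G\|_{L^2L^2}.
\]
\end{lemma}

\begin{proof}
Multiply the primitive by a smooth cutoff equal to one for $|t|\le16T$. The Fourier transform of the product is $(\widetilde G(\tau)+\vartheta(T\tau)\widetilde G(0))/(i\tau)$, with $\vartheta$ Schwartz and $\vartheta(0)=-1$. The part $|\tau|\ge M$ is the remainder in \eqref{XT}. For $|\tau|\le M$ the transform is bounded by $(|\tau|+1/T)^{-1}$ times the right-hand side, since $\widetilde G$ varies on the scale $1/T$.
\end{proof}

\begin{lemma}\label{Bil}
Let $w,w'$ be planar waves with dispersion relations $\La,\La'$ and profiles $\varphi,\varphi'$, whose Fourier supports lie in convex sets $Q,Q'$. Let $\mathcal V$ be the convex hull of $\nabla\La(Q)-\nabla\La'(Q')$, and assume that one coordinate has size at least $\nu$ on $\mathcal V$. Assume that
\[
\mathcal C(t,h)=\int e^{-it(\La(\xi+h)-\La(\xi))}\widehat\varphi(\xi+h)\overline{\widehat\varphi(\xi)}\,d\xi,\qquad t\sim T,
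\]
is negligible for all $h\in Q'-Q'$ with $|h|\ge H$ and $\inf_{V\in\mathcal V}|h\cdot V|\la1/T$. Then, up to a negligible error,
\[
\|ww'\|_{L^2L^2}\lesssim(H/\nu)^{1/2}\|\varphi\|_{L^2}\|\varphi'\|_{L^2}.
\]
\end{lemma}

\begin{proof}
The function $\mathcal C$ is the Fourier transform of $|w|^2$. For a cutoff $\chi$, the integral $\iint\chi(t/T)|w|^2|w'|^2$ is a multiple of
\[
\iiint T\widehat\chi(T\Psi)\,\widehat\varphi(\xi+h)\widehat{\varphi'}(\xi'-h)\overline{\widehat\varphi(\xi)\widehat{\varphi'}(\xi')}\,d\xi\,d\xi'\,dh,
\]
where $\Psi=\La(\xi+h)-\La(\xi)+\La'(\xi'-h)-\La'(\xi')\in h\cdot\mathcal V$. Each $h$ with $|h|\ge H$ contributes negligibly, either through $\widehat\chi$ or through $\mathcal C$. One derivative of $\Psi$ in $h$ has size at least $\nu$, so $\int_{|h|\le H}T|\widehat\chi(T\Psi)|\,dh\lesssim H/\nu$. Schur's test finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{Boot}, II: interactions with Langmuir waves}\label{secP}

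Write $g_T=g_T^\sharp+g_T^\flat$, where $g_T^\sharp$ collects the quadratic interactions of three inertial waves. In this section we prove
\begin{equation}\label{flat}
[g_T^\flat]_T\la T^{-s-2\gamma}.
\end{equation}

We use Lemma \ref{Time} and the factor $\mu_3$ supplied by the divergence in \eqref{Ueq}. We take $M=T^{-\delta_0}/2$, except that $M=T^{-\delta_0}\min(1,\mu_3)/2$ for inertial outputs with $\mu_3\ge T^{-3/5}$. The term $M^{-1}\|G\|_{L^2L^2}$ is acceptable by \eqref{prod}. The cubic terms, and the products containing a remainder $\mathfrak r$, are $\la T^{-1}$ in $L^1L^2$. All products are $\la1$ in $L^1L^2$, which settles inertial outputs with $\mu_3\le T^{-3/5}$.

By duality we are left with the forms
\[
\T=\iint\chi_T(t)e^{-it\tau}u_1u_2\overline{u_3}\,dx\,dt,
\]
where $u_3$ is a wave of norm one and frequency $\mu_3$. We need the bound
\begin{equation}\label{goal}
|\T|\la T^{-s-2\gamma}\cdot\begin{cases}\mu_3^{-1/5}&\text{if $u_3$ is Langmuir},\\ \mu_3^{-1}&\text{if $u_3$ is inertial}.\end{cases}
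\end{equation}

Since $\jb{k}^2\le\La_P^2\le\jb{k}^2+b^2$ and $|\La_I|\le b$, we have $|\Phi|\ga1$ unless exactly two of the three waves are Langmuir and
\begin{equation}\label{mixed}
\pm\Phi=\La_P(\xi)-\La_P(\xi')\pm\La_I(\xi-\xi').
\end{equation}
Here $\xi,\xi'$ are their frequencies multiplied by their signs, so their velocities are $\nabla\La_P(\xi)$ and $\nabla\La_P(\xi')$. We call these interactions \emph{mixed}. The others are negligible by integration in $t$.

Call a wave \emph{rough} if it comes from a recent piece or is an atom with $A\le T^{-s+\gamma}$. The other atoms are \emph{localized}. They satisfy $R\la T^{1-\gamma}$ if Langmuir and $\mu R\la T^{1-\gamma}$ if inertial.

\begin{lemma}\label{Rough}
In a mixed interaction, let $u_1$ be any wave, and let $u_2$ be an old piece or a wave of norm $\la T^{-s+\gamma}$. Then $|\T|\la T^{-3\gamma}\|u_1\|$ for every $\tau$.
\end{lemma}

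\begin{proof}
We have $|\T|\lesssim T^{1/2}\|u_2\|_{L^2L^\infty}\|u_1\|$. By Lemmas \ref{Waves} and \ref{Pieces} and by \eqref{B2}, this suffices unless $u_2$ is an old inertial piece with $T'\le T^{\delta_3}$ and $\mu_2\ge T^{-\delta_3}$. In that case the part of $u_2$ with $|\sin2\theta|\ge T^{-\delta_2}$ is $O(T^{-3/2+C\delta_2})$ by Lemma \ref{LemI}.

The part near the equator lives in $r\le T^{1-\delta_2/2}$, and we may assume that one of the Langmuir waves $u_1,u_3$ has $\rho\gtrsim\mu_2$. The part near the axis lives in $|x|\le T^{1-\delta_2/2}$, and we may assume that one of them has $k\gtrsim\mu_2$. In either case this wave crosses the region at speed at least $T^{-C\delta_3}$. So \eqref{Kato} replaces the factor $T^{1/2}$ by $T^{1/2-\delta_2/4+C\delta_3}$.
\end{proof}

The sum of the localized atoms is the sum of all pieces minus the rough part. Hence Lemma \ref{Rough} accounts for all terms with a rough input, and \eqref{flat} follows from the next lemma.

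\begin{lemma}\label{Loc}
The bound \eqref{goal} holds for a mixed interaction of two localized atoms, if $|\tau|\le2M$.
\end{lemma}

\begin{proof}
\textbf{Step 1: reduction to transversal outputs.} Cut $u_3$ into boxes. We may assume that the three boxes contain an interaction with $|\Phi|\le T^{-\delta_0/2}$, since otherwise $\T$ is negligible. Insert \eqref{planar} and localize smoothly to $r\sim r_0$. The resulting terms satisfy, for any ordering of the three waves,
\begin{equation}\label{Holder}
|\T_{r_0}|\la r_0^{-1/2}\|w_1\|_{L^2L^2(r\sim r_0)}\|w_2w_3\|_{L^2L^2}.
\end{equation}
Say that the inputs are \emph{matched} if their planar velocities satisfy $|V_1-V_2|\le T^{-C_1\kappa/4}(1+|V_1|+|V_2|)$. By Lemma \ref{Triple}(i), each input has $R_j\la T^{1-\gamma}(1+|V_j|)$. So unmatched inputs live in disjoint regions and contribute negligibly. For matched inputs, Lemma \ref{Triple}(ii) shows that a coordinate of $V_3-V_j$ is $\ga1$ on the boxes, for $j=1,2$. By Lemma \ref{Triple}(iii), either one input is a Langmuir atom on a regular box, or both inputs are Langmuir atoms on folded boxes.

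\medskip
\textbf{Step 2: the bound $T^{-1/2}$.} We claim that one Langmuir input, which we label $w_2$, satisfies
\begin{equation}\label{Xray}
\|w_2w_3\|_{L^2L^2}\la T^{-1/2}\mu_2^{1/4}\,\Xi,
\end{equation}
where $\Xi=1$ in the regular case and $\Xi=\mu_3^{-1/2}$ in the folded case.

On a regular box with $\mu_2\le1$, rescale by the lengths $\ell_\rho,\ell_\zeta$ of Lemma \ref{LemP}(ii), and let $\tilde h$ be the rescaled shift. The phase in $\mathcal C(t,h)$ has gradient of size $T\lambda|\tilde h|\gtrsim T\mu_2|h|$, and its higher derivatives are no larger. Each derivative of the amplitude costs $\la R_2\mu_2$. So Lemma \ref{Bil} applies with $H\la R_2/T$ and $\nu\ga1$, and \eqref{atom} gives \eqref{Xray}. For $\mu_2\geq1$ use Lemma \ref{LemP}(i) in the same way.

If both boxes are folded, then the output is inertial, $r_0\sim T$, and the planar frequencies add up to an error $\la1/T$. In this paragraph and the next, the constants in $\lesssim$ are independent of $b$. Since $k,k'\lesssim b$, we have $|\La_P(\xi)-\La_P(\xi')|\lesssim b^2$, and so $|\cos\theta_3|\lesssim b$. By \eqref{grad}, the vertical component of $V_3-V_j$ has size $\nu\sim b/\mu_3$. The shifts to be considered in Lemma \ref{Bil} therefore satisfy
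\begin{equation}\label{slope}
|h_\zeta|\lesssim(|\cos\theta_3|+\mu_3)|h|\lesssim b|h| .
\end{equation}
If one box is at distance at least $c_*b$ from the points $\xi_*$ of Lemma \ref{LemP}(iii), we take it for $w_2$. For the shifts \eqref{slope}, that lemma gives the same lower bound on the gradient of the phase as in the regular case, and \eqref{Xray} follows.

Otherwise both boxes are near the same point $\xi_*$, because $\xi-\xi'$ is nearly horizontal. There $|\La_P(\xi)-\La_P(\xi')|\lesssim b\mu_3$. By the choice of $M$ we may restrict $w_3$ to $|\cos\theta_3|\lesssim\mu_3$, so that $|h_\zeta|\lesssim\mu_3|h|$. Split each input smoothly at distance $\mu_3/100$ from $\xi_*$. The two inner parts cannot produce the frequency $\mu_3$. On an outer part, for $|h|\ll\mu_3$, Lemma \ref{LemP}(iii) gives
\[
|\nabla\La_P(\xi+h)-\nabla\La_P(\xi)|\ge c\mu_3|h|/b-C|h_\zeta|-C|h|^2/b\gtrsim\mu_3|h|/b .
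\]
Derivatives of the amplitude, and higher derivatives of the phase, cost $\la R_2+1/\mu_3$. So Lemma \ref{Bil} applies with $H\la R_2/(\mu_3^2T)$. This proves \eqref{Xray}.

From \eqref{Holder}, \eqref{Xray} and \eqref{Kato},
\begin{equation}\label{half}
|\T_{r_0}|\la T^{-1/2}\mu_2^{1/4}\,\Xi\cdot\min\big(K(u_1),\,(T/r_0)^{1/2}\|\varphi_1\|_{L^2}\big).
\end{equation}
Since $K(u_1)\la\mu_1^{1/4}$, this proves \eqref{goal} if some $\mu_j\le T^{-\delta_3}$. From now on $\mu_1,\mu_2,\mu_3\ge T^{-\delta_3}$.

\medskip
\textbf{Step 3: the region $r\le T^{1-\delta_2}$.} Split the inputs smoothly at $|\partial_\rho\La|=T^{-\delta_2/4}$. Suppose that one of them has $|\partial_\rho\La|\gtrsim T^{-\delta_2/4}$. It is negligible in the region unless its radius exceeds $T^{1-\delta_2/3}$. In that case $A\la T^{-1/2+\delta_2/6+\delta_3}$, and by \eqref{Kato} its $L^2L^2$ norm in the region is $\la T^{1/2-\delta_2/2+\delta_2/8}A\la T^{-\delta_2/5}$. We put the other input in $L^2L^\infty$.

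By \eqref{grad}, it remains to consider inputs within $T^{-\delta_2/5}$ of the axis or, for an inertial input, of the equator. An equatorial inertial input and an axial Langmuir input give $|\Phi|\ge T^{-C\delta_3}$, because $\partial_\rho\La_P\ga\rho$. This term is negligible.

If both inputs are axial, so is the output. Cut them into intervals of length $T^{-C\delta_3}$ in $\zeta$. On the axis $\La_P=\jb{\zeta}$ and $|\La_I|=b$, so the vertical velocities of the inputs differ by at least $T^{-C\delta_3}$. Hence we may assume that one of them has $R\ge T^{1-C\delta_3}$, and so $A\le T^{-1/2+C\delta_3}$. Apply Lemma \ref{Bil} to the two inputs, with this one as $w'$. The relevant shifts are nearly horizontal and $|\partial_\rho^2\La|\ga1$ near the axis, so we can take $H=T^{C\delta_3}R/T$, where $R$ is the radius of the other input. This gives $\|w_1w_2\|_{L^2L^2}\la T^{-1+C\delta_3}$. By \eqref{Kato} and Bernstein's inequality,
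\[
r_0^{-1/2}\|w_3\|_{L^2L^2(r\sim r_0)}\la\min\big(\rho_3^{-1/2},(T\rho_3)^{1/2}\big)\le T^{1/4}.
\]
So \eqref{Holder} gives $T^{-3/4+C\delta_3}$.

\medskip
\textbf{Step 4: the region $r\ge T^{1-\delta_2}$.} Now \eqref{half} gives $|\T_{r_0}|\la T^{-1/2+\delta_2}\|\varphi_1\|_{L^2}$, which suffices if $R_1\ge T^{\delta_1}$. Otherwise $\|\widehat\varphi_1\|_{L^\infty}\la T^{\delta_1/2+\delta_3}$. The same bound then disposes of the part of $\widehat\varphi_1$ within $T^{-2\delta_1}$ of the curve $\Sigma$ of Lemma \ref{Curve}.

On the rest, the Hessian of $\La_1$ has determinant at least $T^{-C\delta_1}$ in absolute value. Cut it into squares of side $T^{-C\delta_1}$ and apply Lemma \ref{Bil} to $w_1,w_3$ with $H=T^{-1+C\delta_1}$. We get $|\T_{r_0}|\la T^{-1/2+C\delta_1}A_2$, which suffices if $R_2\ge T^{1/2}$.

Finally let $R_2\le T^{1/2}$. The planar frequencies add up to an error $O(T^{-1/2})$. On the remaining support Lemma \ref{Curve} gives $|V_1-V_2|+|\Phi|\ge T^{-C\delta_1}\gg|\tau|$. Cut all three waves into sufficiently small squares of side $T^{-C\delta_1}$. For each triple, either the inputs live in disjoint regions or the integral in $t$ is negligible.
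\end{proof}

\section{Proof of Proposition \ref{Boot}, III: interactions of three inertial waves}\label{secI}

Let $F=(\Pi_{I+}f,\Pi_{I-}f)=F^\sharp+F^\flat$, where $F^\sharp$ comes from the $g_T^\sharp$. Thus $\partial_t\widehat{F^\sharp}(\xi)$ is a sum of terms
\begin{equation}\label{Fsharp}
\int e^{it\Phi}B[\widehat F(\xi-\eta),\widehat F(\eta)]\,d\eta,
\end{equation}
with dyadic cutoffs, where $\xi_1=\xi-\eta$, $\xi_2=\eta$ and $\mu_2\lesssim\mu_1$. Interpolating \eqref{flat} with \eqref{der} and summing in $T$, we obtain
\begin{equation}\label{Gflat}
\|\Gamma F^\flat(t)\|_{H^1}\lesssim\eps_1\jb{t}^{1-s-\gamma}.
\end{equation}
Since $\nabla_\eta\Phi=V_1-V_2$, Lemma \ref{Div} gives
\begin{equation}\label{ibp}
e^{it\Phi}B=\frac1{it}\,\mathbf c\cdot\nabla_\eta e^{it\Phi}-ic_0\,\partial_te^{it\Phi},\qquad\mathbf c\in\mu_1\mu_2\M,\quad c_0\in\mu_1\M .
\end{equation}

\begin{lemma}\label{Weighted}
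We have $\|\Gamma F(t)\|_{L^2}\lesssim\eps_1\jb{t}^{1-s-\gamma}$.
\end{lemma}

\begin{proof}
No factor $T^{C\kappa}$ may be lost on the terms containing $\Gamma F^\sharp$. Call a term \emph{tame} if it is a dyadic sum of integrals like \eqref{Fsharp} of one of two kinds:
\begin{itemize}
\item the inputs are $(\Gamma F,F)$ and the symbol is in $\jb{\mu_2}\M$;
\item the inputs are $(F,\Gamma F)$ or $(F,F)$ and the symbol is in $\mu_1\M$.
\end{itemize}
A tame term is $O(\A(\|\Gamma F\|_{L^2}+\|F\|_{L^2}))$ in $L^2$. Indeed, we put the second input in $L^\infty$ in the first case, and the first input in the second case. The sum over its frequency is absorbed by $\A$. In the first case, when $\mu_2\ll\mu_1$, the outputs are almost orthogonal in $\mu_1$. In all other situations we expand the symbol in a Fourier series in the large frequency only. The coefficients, summed over the small frequency, are bounded multipliers acting on the $L^2$ input or on the output.

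Apply $\Gamma$ to \eqref{Fsharp}. When it falls on $B$, the term is tame. When it falls on the first input, \eqref{para} shows that the result is tame, apart from the paraproduct
\[
-e^{it\La_\sigma}\sum_\mu(P_{\ll\mu}m^I)\cdot\nabla P_\mu e^{-it\La_\sigma}\Gamma F_\sigma .
\]
The momentum $m^I$ of $\Pi_IU$ is real, so the symmetric part of this operator is $O(\A)$ on $L^2$.

When $\Gamma$ falls on the exponential, it produces $t$ times the symbol $i|\xi|(V_3-V_1)\in\M$. We use \eqref{ibp}. The first term, integrated by parts in $\eta$, is tame. The second equals
\[
\partial_t(t\B[F,F])-\B[F,F]-t\B[\partial_tF,F]-t\B[F,\partial_tF],
\]
where $\B$ is an operator like \eqref{Fsharp} with symbol in $\mu_1\M$. By Lemma \ref{Pieces}, $\|t\B[F,F]\|_{H^1}\la\eps_1^2T^{1/2-3\delta_0}$ on $I_T$, and the last three terms are $\la\eps_1^2$ in $L^1(I_T)L^2$.

Let $Y=\Gamma F^\sharp-t\B[F,F]$. In the paraproduct we substitute $\Gamma F=Y+(\Gamma F^\flat+t\B[F,F])$ and estimate the bracket in $H^1$. With \eqref{Gflat} we find
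\[
\frac d{dt}\|Y\|_{L^2}\lesssim\A(t)\big(\|Y\|_{L^2}+\eps_1\jb{t}^{1-s-\gamma}\big)+\mathfrak e(t),\qquad\int_{I_T}\mathfrak e\la\eps_1^2 .
\]
Since $\int_{I_T}\A\lesssim\eps_1\ll1$ and $1-s-\gamma>1/4$, Gronwall's inequality gives $\|Y\|_{L^2}\lesssim\eps_1^2\jb{t}^{1-s-\gamma}$.
\end{proof}

Now apply \eqref{ibp} directly to $\chi_T$ times \eqref{Fsharp}. We get $\partial_tg_T^\sharp=\partial_t(\chi_T\B[F,F])+G$, where $G$ is a sum of terms
\begin{equation}\label{sharp}
\frac{\chi_T}t\B[\Gamma F,F],\qquad\frac{\chi_T}t\B[F,F],\qquad\chi_T'\B[F,F],\qquad\chi_T\B[\partial_tF,F],
\end{equation}
with the inputs in either order and symbols in $\mu_1\M$. By Lemmas \ref{Pieces} and \ref{Weighted}, $\|G\|_{L^1L^2}\la T^{-s-\gamma}$ and $\|G\|_{L^2L^2}\la T^{-1}$. The term $\chi_T\B[F,F]$ is a remainder in \eqref{XT}, by \eqref{prod}. So Lemma \ref{Time} gives $[g_T^\sharp]_T\la T^{-s-\gamma}$. Together with \eqref{flat}, this proves the improved bound \eqref{B1}.

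\section{Proof of Proposition \ref{Boot}, IV: decay of the inertial increments}\label{secF}

Let $2T\le T_*$ and $T_1\ge8T$. Lemma \ref{LemI} implies
\[
\|e^{-it\La_I}P_\mu g\|_{L^\infty}\lesssim t^{-1}\mu^3\|P_\mu g\|_{L^1}\lesssim t^{-1}\mu^{3/2}\sum_{l\le2}\|\Gamma^lP_\mu g\|_{L^2}.
\]
With \eqref{der} and interpolation, this settles bounded $T$, the frequencies $\mu\notin[T^{-10},T^\kappa]$, and the angular modes above $T^\kappa$. On the other modes $\Omega$ costs $T^\kappa$ in $L^\infty$. So it suffices to prove
\begin{equation}\label{future}
\|e^{-itL}P_\mu g_T^I(2T)\|_{L^2(I_{T_1})L^\infty}\la\mu^{1/2}T_1^{-1/2}T^{-\beta/4}.
\end{equation}
Fix a small absolute constant $\theta_0$. We split the output smoothly into a \emph{polar} part, $\sin\theta\le2\theta_0$, and an \emph{equatorial} part, $\sin\theta\ge\theta_0$.

\subsection{Terms controlled by the kernel}
By Lemma \ref{LemI} and the Cauchy--Schwarz inequality, a source $F_1F_2$ on $I_T$ contributes
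\begin{equation}\label{kernel}
\la\mu^2T_1^{-1}\|F_1\|_{L^2L^2}\ \sup_y\|\mathsf w(\cdot-y)F_2\|_{L^2L^2}
\end{equation}
to the $L^\infty$ norm at times in $I_{T_1}$. Here $\mathsf w=\jb{z}^{-1/2}$ for the polar part and $\mathsf w=\jb{x_h}^{-1/2}$ for the equatorial part. Call the source \emph{admissible} if the product of the two norms is $\la T^{-\beta/4}$. This covers the cubic terms, the terms containing a remainder $\mathfrak r$, and errors which are small in $L^1_{t,x}$.

We may also discard a product whose time frequencies stay at distance $\gtrsim1$ from those of the output. Indeed, its contribution vanishes if $\chi_T$ is replaced by a smooth truncation to time frequencies below $T^{-1/2}$, and the difference of the two cutoffs is $O(T^{-10}\jb{t}^{-10})$. This removes all interactions except the mixed ones and those of three inertial waves. It also removes three inertial waves that all have $\sin\theta\le4\theta_0$, for then $|\Phi|\ge b/2$.

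For the other inertial interactions we use \eqref{sharp}; the total derivative integrates to zero. The last term in \eqref{sharp} is admissible because $\|\N\|_{L^2L^2}\la T^{-1/2-3\delta_0}$. For the other terms, observe that $\Gamma F/T$ has $X_T$ norm $\la T^{-s}$ on $I_T$, up to a constant in the modulation threshold. Indeed, by \eqref{der}, $\Gamma$ acts on $P_\mu g_{T'}$ as multiplication by $\mu x$ restricted to $\mu|x|\la T'$, up to a bounded multiplier and a negligible error. For the equatorial part we apply \eqref{LS} to the undifferentiated input. For the polar part one input has $\sin\theta\ge\theta_0$, hence vertical velocity $\ga1$, and we apply \eqref{Kato} to it. In both cases the product in \eqref{kernel} is $\la T^{1/2-s}=T^{-\beta}$.

\subsection{Mixed interactions}
Here both inputs are Langmuir. We show that, apart from admissible terms, the output is a sum of $\la1$ profiles $\psi$. Each is produced by two localized atoms and is supported where $k\sim\mu$ and $|\sin2\theta|\sim d\ge T^{-30}$, with
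\begin{equation}\label{thin}
\|\psi\|_{L^2}\la\mu^{-1}d^{1/2}T^{-1/2-\beta/4},\qquad\sin\theta\ga1/T\ \text{ on the support}.
\end{equation}

\emph{The equatorial part.} A product with a rough input is admissible by \eqref{LS}. For two localized atoms use \eqref{null} and
\[
\zeta_1\La_2-\zeta_2\La_1=\zeta_1(\La_3-\Phi)-\zeta_3\La_1 .
\]
Since $|\La_1|,|\La_2|\ge1$, the symbol $B$ is a sum of products of multipliers, each with a factor $\Phi$, $\La_3$ or $\zeta_3$. A factor $\Phi$ replaces $\chi_T$ by $\chi_T'$, which gives an admissible term. The other two factors are $\la d$, so Lemma \ref{Loc} gives \eqref{thin}. The part with $d\le T^{-30}$ is covered by the kernel bound, thanks to the same factor.

\emph{The polar part.} Cut both inputs into boxes. In the notation of \eqref{mixed}, we may assume that $\xi-\xi'$ lies in the polar cone and that
\begin{equation}\label{polar}
\La_P(\xi)-\La_P(\xi')=b\,(1+O(\theta_0^2+b)).
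\end{equation}
Then $k\gtrsim\sqrt b$. If $k'\le C_0b$, then $\xi$ is nearly vertical. If $k'\ge C_0b$, then $\max(|\zeta|,|\zeta'|)\gtrsim|\xi-\xi'|\gtrsim b$. In both cases, by \eqref{grad}, one input has vertical velocity $\ga1$. So by \eqref{Kato} the term is admissible if $\|u_1\|\|u_2\|\la T^{-1/2-\beta/2}$.

In the remaining case both inputs are localized atoms, and $R_1R_2\la T^{1-\beta/2}$. Each radius is $\ga1/\max(\rho,\rho')$, so both are $\la T^{1-\beta/2}\max(\rho,\rho')$. Recall that $\partial_\rho\La_P\ga\rho$. The product is therefore negligible unless the inputs are matched and their horizontal speeds agree up to a factor $1+b^2$.

By Lemma \ref{LemP}(i) and \eqref{polar}, matching forces $k'\le C_0b$. Hence $k^2/(2b)$ is close to $1$, and the common velocity is nearly vertical, of size about $\sqrt{2b}$. By \eqref{grad} this requires $|\zeta'|\lesssim\rho'$ and $|\zeta'|\lesssim_b\rho'^2$. The same formulas give
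\[
\partial_\rho\La_P(\xi)\le(1-b/3)\rho,\qquad\partial_\rho\La_P(\xi')\ge(1-Cb^2)\rho' .
\]
So $\rho-\rho'\gtrsim_b\rho$. The output thus has $\mu\sim_b1$ and $d\gtrsim_b\rho\ge\rho'$, with $\rho\ga1/T$.

The atom at $\xi'$ has $R\ga\rho'^{-2}$, so its quantity $K$ is $\la\rho'^{3/4}$. The box of $\xi$ is regular, and \eqref{half} bounds the output by $T^{-1/2}d^{3/4}$. Lemma \ref{Loc} bounds it by $T^{-s}$. Interpolation gives $T^{-1/2-\beta/4}d^{9/16}$, which implies \eqref{thin}.

\subsection{Conclusion}
It remains to prove \eqref{future} for the profiles \eqref{thin}. If $T_1\ge T^{1000}$, use the $t^{-3/2}$ bound of Lemma \ref{LemI}; the source is $\la T$ in $L^1_{t,x}$. Let $T_1\le T^{1000}$. If $dT_1\la T$, then \eqref{future} follows from Lemma \ref{Waves}(iii) at time $T_1$.

Suppose that $dT_1\ge T^{1+C\kappa}$. Differentiating the integral that defines $\widehat\psi$, with the derivatives placed on the input of higher frequency, shows that $\psi$ is concentrated in $r\la T/\mu$. Its horizontal speed is $\sim d/\mu$, so on $I_{T_1}$ the wave lives in $r\gtrsim dT_1/\mu$. By Lemma \ref{LemI} and the $TT^*$ argument, its planar waves are $\la\mu(\sin\theta)^{-1/2}\|\psi\|_{L^2}\la\mu T^{1/2}\|\psi\|_{L^2}$ in $L^2L^\infty$. So \eqref{planar} gives the bound
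\[
(\mu/(dT_1))^{1/2}\,\mu T^{1/2}\|\psi\|_{L^2}\la\mu^{1/2}T_1^{-1/2}T^{-\beta/4}.
\]
This proves the improved bound \eqref{B2} and completes the proof of Proposition \ref{Boot}. \qed

\appendix

\section{The functions $\La_P$ and $\La_I$}\label{AppA}

We use three standard facts from real algebraic geometry; see \cite{BCR,Wo}. The sets of a semialgebraic family have boundedly many connected components. A positive semialgebraic function of $\Theta$ is at least $\Theta^{-C}$ for large $\Theta$. In a ball of radius $\Theta\geq1$ in $\R^d$, the $\epsilon$-neighborhood of a fixed algebraic hypersurface has measure $O(\epsilon\Theta^{d-1})$.

Differentiating \eqref{roots}, we obtain
\begin{equation}\label{grad}
\begin{aligned}
\partial_\rho\La_P&=\frac\rho{\La_P}\Big(1+\frac{b^2\zeta^2}{k^4}\Big),&\qquad\partial_\zeta\La_P&=\frac\zeta{\La_P}\Big(1-\frac{b^2\rho^2}{k^4}\Big),\\
\partial_\rho\La_I&=-\frac{b\rho\zeta}{k^3},&\partial_\zeta\La_I&=\frac{b\rho^2}{k^3},
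\end{aligned}
\end{equation}
where each term on the right is multiplied by a factor $1+O(b^2)$.

\begin{lemma}\label{LemI}
Let $\mathcal K$ be the kernel of $e^{-it\La_I}\mathfrak a(D)$, with $\mathfrak a$ a symbol of order zero supported in $k\sim\mu$. Then
\[
|\mathcal K|\lesssim\mu^3\jb{t}^{-1}\cdot\begin{cases}\jb{\mu z}^{-1/2}&\text{if $\sin\theta\le1/2$ on the support},\\ \jb{\mu x_h}^{-1/2}&\text{if $\sin\theta\gtrsim1$ on the support}.\end{cases}
\]
The part with $|\sin2\theta|\sim d$ is $O(\mu^3d^{-1}|t|^{-3/2})$, and the corresponding planar kernel is $O(\mu^2/(|t|\sin\theta))$.
\end{lemma}

\begin{proof}
The planar Hessian of $\cos\theta$ has determinant $-\sin^2\theta/k^4$, and the third eigenvalue of its Hessian in $\R^3$ is $-\cos\theta/k^2$. On $|\sin2\theta|\sim d$, rescale $(\xi_h,\zeta)$ by $(\mu d,\mu)$ and set $\lambda=d^2$ near the axis. Near the equator, rescale by $(\mu,\mu d)$ and set $\lambda=d$. Up to a constant, $\La_I/(b\lambda)$ becomes a uniformly smooth function with uniformly nondegenerate Hessian, in two and in three dimensions; the factor $\varpi^{-1/2}$ changes it by $O(b^2)$.

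Stationary phase gives the planar bound. In $\R^3$ it gives
\[
\mu^3\lambda\jb{\lambda t}^{-3/2}(1+y/\jb{\lambda t})^{-2},
\]
with $y=\mu|z|$ near the axis and $y=\mu r$ near the equator. Now sum over dyadic $\lambda$.
\end{proof}

The next lemma concerns the plane $(\rho,\zeta)$. Let $\tilde k=k/b$ and
\[
\F=\{|\tilde k^2-\sin^2\theta|\le b\,(\tilde k^2+\sin^2\theta)\}.
\]
Let $\F'$ be the same set with $2b$ in place of $b$ on the right.

\begin{lemma}\label{LemP}
There are absolute constants $C_0,c_*>0$ such that the following hold for small $b$.

(i) On $k\ge C_0b$, $\La_P$ coincides with a function on $\R^2$ whose Hessian is $\gtrsim\jb{k}^{-3}$.

(ii) For $k\le1$ let $\ell_\rho=|\rho|+k^2$, $\ell_\zeta=|\zeta|+k^2$ and $\lambda=(\ell_\rho\ell_\zeta/k^2)^2\gtrsim k^2$. Then $\ell_\rho^i\ell_\zeta^j|\partial_\rho^i\partial_\zeta^j\La_P|\lesssim_b\lambda$ for $i+j\ge1$, and $\lambda/\min(\ell_\rho,\ell_\zeta)\lesssim_b1+|\nabla\La_P|$. Outside $\F$ we have $(\ell_\rho\ell_\zeta)^2|\det\nabla^2\La_P|\gtrsim_b\lambda^2$.

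(iii) On $\F'$ we have $\nabla\La_P=(b\operatorname{sgn}\rho,0)+O(b^2)$. There are four points $\xi_*$, close to $(\pm b/2,\pm b/2)$, such that within distance $3c_*b$ of each of them
\[
|\partial_\rho\nabla\La_P|\gtrsim|\xi-\xi_*|/b,\qquad\partial_\zeta^2\La_P\sim1,\qquad|\nabla^2\La_P|+b|\nabla^3\La_P|\lesssim1 .
\]
At points of $\F'$ at distance at least $c_*b$ from them, $\partial_\rho^2\La_P\sim_b\lambda/\ell_\rho^2$ and $|\partial_\rho\partial_\zeta\La_P|\lesssim\partial_\rho^2\La_P$. Constants without a subscript are absolute.

(iv) If $\nabla^2\La_P(\xi)e=0$ with $e\ne0$, then $\xi$ is a nondegenerate saddle point of $e\cdot\nabla\La_P$. The map $\nabla\La_P$ has finite fibers in $\F'$. Consequently, for large $\Theta$, the preimage in $\F'\cap\{k\ge1/\Theta\}$ of a disc of radius $\Theta^{-C}$ is covered by boundedly many discs of radius $1/\Theta$.
\end{lemma}

\begin{proof}
For (i), cut off $\La_P-\jb{k}$ to $k\gtrsim C_0b$. Its second derivatives are then $O(b^2k^{-2}\jb{k}^{-1})\ll\jb{k}^{-3}$. This also gives (ii) for $k\ge C_0b$.

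For $k\le C_0b$ use the variable $\tilde\xi=\xi/b$. By \eqref{roots}, $\La_P=1+b^2(\Psi_0+b^2\Psi_1)$, where $\Psi_1$ is a smooth function of $(\tilde k^2,\sin^2\theta,b^2)$ and
\[
\Psi_0=\frac{\tilde k^2+\sin^2\theta}2=\tilde\rho+\frac{(\tilde k-\sin\theta)^2}2,\qquad\det\nabla^2\Psi_0=\frac{(\tilde k^2-\sin^2\theta)(\tilde k^2+\cos^2\theta)}{\tilde k^4}.
\]
Define $\tilde\ell_\rho,\tilde\ell_\zeta,\tilde\lambda$ as in (ii), so that $\tilde\lambda\sim(\tilde k^2+\sin^2\theta)(\tilde k^2+\cos^2\theta)$. After rescaling by these lengths, the derivatives of $\tilde k^2$ and $\sin^2\theta$ are $O(\tilde\lambda)$, hence so are those of $\Psi_0$ and $\Psi_1$. The rescaled Hessian of $\Psi_0/\tilde\lambda$ has determinant comparable to $(\tilde k^2-\sin^2\theta)/(\tilde k^2+\sin^2\theta)$, and $b^2\Psi_1$ changes it by $O(b^2)$. This proves (ii).

By symmetry let $\rho>0$. The set $\F'$ lies within rescaled distance $O(b)$ of the circle $y:=\tilde k-\sin\theta=0$. On this circle
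\[
\nabla\Psi_0=(1,0),\qquad\nabla^2\Psi_0=\nabla y\otimes\nabla y,\qquad\nabla y=(-\cos2\theta,\sin2\theta)/\sin\theta .
\]
If $e$ is tangent to the circle at a point, the Hessian of $\partial_e\Psi_0$ there has determinant $-(\nabla y\wedge\nabla\partial_ey)^2$. This is negative because the circle is curved. It is uniformly negative in the rescaled variables as $\tilde k\to0$, where the circle becomes the parabola $\rho=\zeta^2$. So the saddle property persists under the perturbation $b^2\Psi_1$. The tangent is horizontal only where $\cos2\theta=0$. There the implicit function theorem gives a nondegenerate critical point $\xi_*$ of $\partial_\rho\La_P$. This proves (iii) and the first claim of (iv).

Suppose that $\nabla\La_P=V$ on an arc in $\F'$. Then $0<|V|<1$ and $\La_P=V\cdot\xi+c$ on the arc. Substitute $\omega=V\cdot\xi+c$ in $k^2$ times \eqref{char}. The resulting polynomial vanishes to second order on the arc, so it has a repeated factor vanishing there. Its leading form is $k^2(V\cdot\xi)^2((V\cdot\xi)^2-k^2)$, whose only repeated factor is $V\cdot\xi$. So the arc is a segment on which $\La_P$ is constant. This contradicts analyticity and $\La_P\to\infty$. The last claim now follows from compactness and the semialgebraic facts above.
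\end{proof}

\section{Analysis of the resonances}\label{AppB}

In the next lemma velocities are compared through the pairs $(|\nabla_h\La|,\partial_3\La)$.

\begin{lemma}\label{Triple}
There is $C=C(b)$ with the following property. Let $\Theta\ge2$, let $\xi,\xi'\in\R^3$ have norm at most $\Theta$, and set $\eta=\xi-\xi'$. Assume that $|\La_P(\xi)-\La_P(\xi')\pm\La_I(\eta)|\le\Theta^{-C}$. Let $V,V',V_I$ be the velocities of $\La_P$ at $\xi$ and $\xi'$ and of $\pm\La_I$ at $\eta$. Then:

(i) $1+|V_I|\gtrsim_b1/|\eta|$;

(ii) $|V-V_I|+|V'-V_I|\ge\Theta^{-C}(1+|V_I|)$;

(iii) if $\xi\in\F'$, then $|V-V_I|\ge b^2$.
\end{lemma}

\begin{proof}
(i) We have $|\La_P(\xi)-\La_P(\xi')|\le|\eta|+b^2$. So $|\eta|\le b/10$ forces $|\cos\theta_\eta|\le1/2$, and \eqref{grad} applies.

(iii) Otherwise $V_I=(b,0)+O(b^2)$, and \eqref{grad} gives $\sin\theta_\eta\lesssim b$ and $|\eta|\lesssim b$. Then $|\La_I(\eta)|\ge b/2$, while $k,k'\lesssim b$ gives $|\La_P(\xi)-\La_P(\xi')|\lesssim b^2$.

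(ii) Suppose not, and let $k\ge k'$. Fix an absolute constant $C_2\gg C_0$. We write $o(1)$ for quantities which are below any prescribed power of $1/\Theta$ once $C$ is large.

If $k'\ge C_0b$, Lemma \ref{LemP}(i) gives $(\rho,\zeta)-(\rho',\zeta')=o(1)$. Then $\cos\theta_\eta=o(1)$, so the common velocity, which is bounded, is vertical up to $o(1)$. Hence $\rho,\rho'=o(1)$ and $\eta=o(1)$. This contradicts (i).

If $k\le C_2b$, then $|\La_I(\eta)|\lesssim b^2$, so $|V_I|\gtrsim b/|\eta|\gtrsim b/k$. But $|V|\lesssim k+b^2/k\lesssim b^2/k$.

Finally let $k'\le C_0b$ and $k\ge C_2b$, so that $k^2\lesssim b$. Up to small relative errors, $\eta=\xi$ and
\[
V=k(\sin\theta,\cos\theta),\qquad V_I=\frac{b\sin\theta}k(|\cos\theta|,\pm\sin\theta).
\]
Equality of the velocities forces $\sin\theta\approx|\cos\theta|$ and $k^2\approx b/\sqrt2$. The resonance condition gives $k^2/2\approx b/\sqrt2$, a contradiction.
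\end{proof}

\begin{lemma}\label{Curve}
For each mixed interaction there is an algebraic curve $\Sigma\subset\R^2$, containing $\{\det\nabla^2\La_1=0\}$, with the following property. If $\Theta\geq2$ and the planar frequencies $\xi_1$, $\xi_2$, $\xi_3=\xi_1+\xi_2$ satisfy
\[
1/\Theta\le|\xi_j|\le\Theta,\qquad|V_3-V_1|\ge1/\Theta,\qquad\operatorname{dist}(\xi_1,\Sigma)\ge1/\Theta,
\]
then $|V_1-V_2|+|\Phi|\ge\Theta^{-C}$.
\end{lemma}

\begin{proof}
By the semialgebraic facts, it suffices to show that the projection of $\{V_1=V_2\ne V_3,\ \Phi=0\}$ to the variable $\xi_1$ has empty interior. Suppose not. After removing critical values, we find analytic local inverses $\xi_1(V)$, $\xi_2(V)$ of the two velocity maps, on an open set where $V_\rho\ne0$, with $\Phi\equiv0$ and $V_3\ne V$. Differentiating gives $(V_3-V)\cdot d\xi_3=0$. The Jacobian of $\xi_3(V)$ is symmetric, so $\xi_3$ is constant along the flow of $V_3-V$.

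We thus obtain a fixed $\xi_3\ne0$ and an arc of pairs $(\xi_1,\xi_3-\xi_1)$ with equal velocities. Their common velocity moves on a line $\mathcal L$ which contains $V_3$ and is not the vertical axis. Along any analytic curve, $\nabla\La_P$ is meromorphic in the parameter, even at the origin. So these identities persist under analytic continuation of the arc.

\emph{Case 1: one input is inertial.} The map $\nabla\cos\theta$ is a diffeomorphism from each half-plane $\pm\rho>0$ onto the upper half-plane. By \eqref{grad} and the proof of Lemma \ref{LemI}, $\nabla\La_I$ is a proper local diffeomorphism between the same sets, hence a diffeomorphism. So we can continue the arc until $V\to\infty$ along $\mathcal L$. The inertial frequency then tends to zero, and the Langmuir frequency tends to $\xi_3$, where the velocity is finite. This is a contradiction.

\emph{Case 2: both inputs are Langmuir.} With $\eta=\pm\xi_3$, we have $\nabla\La_P(\xi+\eta)=\nabla\La_P(\xi)\in\mathcal L$ for $\xi$ on an algebraic arc. Continue the arc along the real locus of the normalization of its projective closure. By Lemma \ref{LemP}(i), one of $\xi$, $\xi+\eta$ always has norm at most $C_0b$. So we obtain a bounded closed curve $\mathcal G$, traversed injectively except at finitely many points. Let $e\ne0$ be normal to $\mathcal L$. The odd function $E=e\cdot\nabla\La_P$ equals a constant $c$ on $\mathcal G$ and on $\mathcal G+\eta$.

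We claim that both curves pass through the origin. Otherwise $E=c$ on a simple closed curve which avoids the origin. If this curve does not enclose the origin, then $E$ has a local extremum inside it, contrary to Lemma \ref{LemP}(iv). If it does, then it meets its reflection through the origin, so $c=0$. It also meets both coordinate axes, where $\nabla\La_P$ is nonzero and parallel to the axis. This forces $e=0$ and proves the claim.

It follows that $\mathcal L$ contains $\pm\nabla\La_P(\eta)$, so $\mathcal L=\R\nabla\La_P(\eta)$. It also contains $\nabla\La_I(\eta)$. Off the vertical axis these two gradients are independent, since $\La_P^2+\La_I^2=\jb{k}^2+b^2$ and $\La_P\La_I=b\jb{k}\cos\theta$. So $\eta$ lies on that axis and $\mathcal L$ is the vertical axis, a contradiction.
\end{proof}

\begin{lemma}\label{Div}
For three inertial waves with $\mu_2\lesssim\mu_1$, we have $B=\mathbf c\cdot(V_1-V_2)+c_0\Phi$ with $\mathbf c\in\mu_1\mu_2\M$ and $c_0\in\mu_1\M$.
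\end{lemma}

\begin{proof}
Let $\iota_j=\pm$ be the signs of the waves, and let
\[
Z=\{\iota_1=\iota_2,\ \zeta_1=\zeta_2=0,\ \rho_1=\rho_2\}.
\]
The functions $\Phi$, $\La_3$ and $V_1-V_2$ vanish on $Z$. The ratio $\zeta/\La_I$ is smooth and rotation invariant, so by \eqref{null} $B$ vanishes on $Z$ too.

We work in the normalized variables $\tilde\xi_j=\xi_j/\mu_j$, with $\tilde V_j=\mu_jV_j/b$. The ratio $\lambda\in[0,1]$ of the smallest to the largest frequency is treated as a parameter. In each case below we choose a smooth multiple $\mathbf G$ of $V_1-V_2$, and we divide $B$ locally by $(\mathbf G,\Phi/b)$. This is possible where these functions do not all vanish. It is also possible, by Taylor's formula, where their differentials have rank three at a point of the codimension three manifold $Z$. Both conditions are open. Moreover $\La_I/b$ is $O(b^2)$-close to $\cos\theta$ in the normalized variables, uniformly in the scale. By compactness and a partition of unity, it suffices to check the conditions for $\cos\theta$.

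The velocity of this model is $\iota(-\zeta\xi_h,\rho^2)/k^3$. It vanishes exactly on the axis. Off the axis it determines $\iota$. It determines $\xi$ up to sign if $\zeta\ne0$, and it determines $\rho$ if $\zeta=0$.

\emph{Case 1: comparable frequencies.} Here $B\in\mu_1\M$, and we take $\mathbf G=\mu_1(V_1-V_2)/b$. If both inputs are on the axis, or if $\xi_1=\xi_2$ is off the equator, then $\Phi\ne0$. So the common zeros lie in $Z$. Let $\omega_j=\xi_{j,h}/\rho_j$. On $Z$, the differentials of $\mathbf G_z$, $\mathbf G_h$ and $\Phi$ are nonzero multiples of
\[
d(\rho_1-\rho_2),\qquad\omega_1d\zeta_1-\omega_2d\zeta_2,\qquad(\iota_3/\rho_3-\iota_1/\rho_1)\,d(\zeta_1+\zeta_2).
\]
The rank is three, because $\omega_1\ne-\omega_2$, and $\rho_3=2\rho_1$ if $\omega_1=\omega_2$.

\emph{Case 2: $\lambda=\mu_3/\mu_1\to0$.} Here $B\in\mu_3\M$. If $\iota_1\ne\iota_2$, take $\mathbf G$ as before. At $\lambda=0$ it vanishes only on the axis, where $|\Phi|\ge b$.

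If $\iota_1=\iota_2$, take $\mathbf G=\mu_1(V_1-V_2)/(b\lambda)$, which is smooth because the velocity is even. At $\lambda=0$ we have $\mathbf G=\iota_1\nabla^2(\cos\theta)(\tilde\xi_1)\tilde\xi_3$ and $\Phi/b=\iota_3\cos\theta_3$. These vanish together only if $\tilde\zeta_1=\tilde\zeta_3=0$ and $\tilde\xi_1\perp\tilde\xi_3$. This is the limit of $Z$, which is defined by the vanishing of $\tilde\zeta_1$, $\tilde\zeta_3$ and $y=2\tilde\xi_{1,h}\cdot\tilde\xi_{3,h}-\lambda\tilde\rho_3^2$. There $d\Phi$ is a nonzero multiple of $d\tilde\zeta_3$, and $d\mathbf G_z$ is one of $dy$. Modulo $d\tilde\zeta_3$, the differential $d\mathbf G_h$ is a nonzero multiple of $\tilde\xi_{3,h}\,d\tilde\zeta_1$. So the rank is three, and $\mathbf c\in\mu_3\mu_1\lambda^{-1}\M=\mu_1^2\M$.

\emph{Case 3: $\lambda=\mu_2/\mu_1\to0$.} Here $B\in\mu_1\M$, and we take $\mathbf G=\mu_2(V_1-V_2)/b=\lambda\tilde V_1-\tilde V_2$. At $\lambda=0$ it vanishes only if $\xi_2$ is on the axis. Then $\Phi=0$ requires $\iota_3\ne\iota_1$ and $|\cos\theta_1|=1/2$. Near such a point $\tilde V_{1,z}\ne0$, and $\tilde V_{2,z}=\varsigma|\tilde V_{2,h}|^2$ with $\varsigma$ smooth; this holds for all small $b$, by \eqref{grad}. Hence
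\[
\lambda\big(\tilde V_{1,z}-\lambda\varsigma|\tilde V_{1,h}|^2\big)=\mathbf G_z-\varsigma\,\mathbf G_h\cdot(2\lambda\tilde V_{1,h}-\mathbf G_h),
\]
so $\lambda\in\M\cdot\mathbf G$. Since $\iota_3\ne\iota_1$, \eqref{para} gives $B\in\mu_1\lambda\M+\mu_1\Phi\M$, and the required decomposition follows.
\end{proof}

\end{document}
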